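\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title{Statistics of lattice points in balls and thin shells
for three-dimensional lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Heath-Brown and Bleher, the normalized remainder in the
circle problem has a limiting distribution for every planar lattice. We
determine exactly which lattices in $\R^3$ have the same property. They
are the irrational lattices that cannot be approximated by rational ones
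at a certain explicit, essentially exponential, rate. We also find the
asymptotics of the variance for every irrational lattice, complementing
Jarn\'ik's theorem for rational ones. As an application, the number of
points of a generic lattice in a spherical shell of slowly shrinking
width is Gaussian.

Dimension three is critical for this problem, since close pairs of
lattice points may contribute equally at all frequencies. We show that
they contribute only in the presence of a very good rational
approximation, and we then compute their contribution.
\end{abstract}

\section{Introduction}

We study the lattice point problem for ellipsoids in three dimensions.
Let $\Lambda\subset\R^3$ be a lattice of covolume one, and put
\[
N_\Lambda(t)=\#\{v\in\Lambda:\ |v|\le t\},\qquad
\Delta_\Lambda(t)=N_\Lambda(t)-\frac{4\pi}{3}t^3 .
\]
The remainder is conjectured to be $O(t^{1+\epsilon})$, so the natural
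normalization is
\[
F(t)=F_\Lambda(t):=\frac{\Delta_\Lambda(t)}{t}.
\]
We say that $F$ \emph{has a limiting distribution} if the law of $F(t)$,
with $t$ uniform in $[T,2T]$, converges weakly to a probability measure
as $T\to\infty$.

In the plane the corresponding question is settled. Heath-Brown
\cite{HB} proved that a limiting distribution exists for $\Z^2$, and
Bleher \cite{B} did so for every lattice. For thin annuli Bleher and
Lebowitz \cite{BL} conjectured a Gaussian law. When the width shrinks
more slowly than any power of the radius, this was proved by Hughes and
Rudnick \cite{HR} for $\Z^2$ and by Wigman \cite{W} for generic
lattices.

In space the answer must depend on the lattice. Call $\Lambda$
\emph{rational} if its Gram matrix is proportional to an integer matrix.
For such lattices Jarn\'ik \cite{J} showed that the mean square of $F$
grows like a multiple of $\log T$. Bleher and Bourgain \cite{BB}
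obtained a limiting distribution for the standard lattice after moving
the centre of the ball to a Diophantine point. For an arbitrary lattice
the mean square is $O(\log^2T)$, by Iosevich, Sawyer and Seeger
\cite{ISS}. As far as we know, the existence of a limiting distribution
has remained open for irrational lattices.

To state the criterion, let $A$ be the Gram matrix of a basis of the
dual lattice $\Lambda^*$, so that $\det A=1$. Write $A[x]=x^{T}Ax$ and
$e(z)=e^{2\pi iz}$. Let $\BB$ be the set of positive definite symmetric
$3\times3$ integer matrices with coprime entries. For $B\in\BB$ define
its \emph{height} and its \emph{distance} from $A$ by
\[
h(B)=(\det B)^{1/3},\qquad d(B)=\Big\|A-\frac{B}{h(B)}\Big\|,
\]
and set
\[
\kappa(B)=\frac{4\,\Sing(B)}{h(B)},\qquad
\Sing(B)=\sum_{q\ge1}\ \sum_{\substack{a \bmod q\\ (a,q)=1}}
\Big|\frac1{q^3}\sum_{x \bmod q}e\Big(\frac{aB[x]}{q}\Big)\Big|^2 .
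\]
We will see that $1\le\Sing(B)\ll_\epsilon h(B)^\epsilon$.

Formally, Poisson summation gives
\begin{equation}\label{eq:series}
F(t)\sim-\frac1\pi\sum_{k\in\Lambda^*\setminus\{0\}}
\frac{\cos(2\pi t|k|)}{|k|^2}.
\end{equation}
Let $r(\lambda)$ be the number of $k\in\Lambda^*$ of length $\lambda$.
For irrational $\Lambda$ we will show that
\[
C_\Lambda:=\frac1{2\pi^2}\sum_{\lambda>0}\frac{r(\lambda)^2}{\lambda^4}
<\infty .
\]
The series \eqref{eq:series} then defines an almost periodic function in
the Besicovitch space $B^2$. Its value distribution $\mu_\Lambda$ has
mean $0$ and variance $C_\Lambda$. The question is whether the series
really describes $F$.

\begin{theorem}\label{thm:main}
The function $F_\Lambda$ has a limiting distribution if and only if
$\Lambda$ is irrational and
\begin{equation}\label{eq:D}
\kappa(B)\,\log^+\frac1{d(B)}\longrightarrow0
\qquad\text{as } h(B)\to\infty,\ B\in\BB .
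\end{equation}
In that case the limit is $\mu_\Lambda$, and $F_\Lambda$ is
$B^2$-almost periodic with Fourier series \eqref{eq:series}.
\end{theorem}

\paragraph{Remark:} Condition \eqref{eq:D} does not depend on the
basis. It fails if $d(B)\le e^{-h(B)}$ infinitely often, and it holds if
$d(B)\ge\exp(-h(B)^{1-\epsilon})$ for all large $h(B)$. In particular it
holds as soon as one ratio of entries of $A$ is irrational and not a
Liouville number. Thus the theorem applies to the ellipsoids
$x^2+y^2+\xi z^2\le t^2$ with $\xi=\sqrt2$, $e$ or $\pi$.

\medskip
The next two results describe what happens without \eqref{eq:D}. Put
\[
\RR(T)=\sup_{B\in\BB}\ \kappa(B)\,
\log^+\min\Big(T,\frac1{T\,d(B)}\Big).
\]

\begin{theorem}\label{thm:var}
For every irrational lattice,
\[
\frac1T\int_T^{2T}F_\Lambda(t)^2\,dt\sim C_\Lambda+\RR(T)
\qquad (T\to\infty).
\]
\end{theorem}

\begin{theorem}\label{thm:conv}
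Suppose that $\Lambda$ is irrational and that the quantity in
\eqref{eq:D} is unbounded. Then for every $u\ge0$ the law of
$F_\Lambda$ converges, along some sequence $T\to\infty$, to the
convolution of $\mu_\Lambda$ with the centred Gaussian of variance $u$.
\end{theorem}

The hypothesis of theorem \ref{thm:conv} holds on a dense $G_\delta$
set of lattices, while \eqref{eq:D} holds almost everywhere.

Our estimates are strong enough to treat thin shells. Let
\[
S_\Lambda(t,\rho)=\frac{\Delta_\Lambda(t+\rho)-\Delta_\Lambda(t)}{t}.
\]
As in \cite{W}, a tuple $\xi$ of real numbers is \emph{strongly
Diophantine} if for every $n$ there is $K_n$ with the following
property: every nonzero value $P(\xi)$ of an integer polynomial of
degree at most $n$ and height at most $X$ satisfies
$|P(\xi)|\gg X^{-K_n}$. We call $\Lambda$ \emph{generic} if the five
ratios $A_{ij}/A_{11}$, with $i\le j$ and $(i,j)\ne(1,1)$, are
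algebraically independent and form a strongly Diophantine tuple. Almost
every lattice is generic, by Kleinbock and Margulis \cite{KM}.

\begin{theorem}\label{thm:shell}
Let $\Lambda$ be generic. Suppose that $\rho=\rho(T)\to0$ and
$\rho\gg T^{-\delta}$ for every $\delta>0$. Then for every interval
$\mathcal A$,
\[
\lim_{T\to\infty}\frac1T\meas\Big\{t\in[T,2T]:\
\frac{S_\Lambda(t,\rho)}{\sqrt{8\pi\rho}}\in\mathcal A\Big\}
=\frac1{\sqrt{2\pi}}\int_{\mathcal A}e^{-x^2/2}\,dx .
\]
\end{theorem}

\paragraph{Remark:} The restriction on $\rho$ is the same as in
\cite{HR,W}. We do not prove the Bleher--Lebowitz conjecture for widths
that decay like a power of $T$, either in the plane or in space.

\medskip
In the plane, an upper bound of roughly the right order for the number
of close pairs of lattice points is enough to remove the smoothing
\cite{W}. In space such a bound gives only $O(1)$ for each dyadic range
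of frequencies, and there are $\log T$ ranges. Even the asymptotic
formula of Eskin, Margulis and Mozes \cite{EMM} cannot be summed over
them. We use instead an inverse theorem, proposition
\ref{prop:inverse}: a range that contributes noticeably forces a
rational approximation of small height. Its proof combines a gap
principle of G\"otze \cite{G} with a classical lemma of Vinogradov.
Both are proved below in the form we need.

\section{The distribution of the smooth remainder}

Fix a smooth even function $\psi$ that equals $1$ on $[-1,1]$, vanishes
outside $[-2,2]$, and is non-increasing on $[0,\infty)$. Define
\[
f_M(t)=-\frac1\pi\sum_{k\in\Lambda^*\setminus\{0\}}
\psi\Big(\frac{|k|}{M}\Big)\frac{\cos(2\pi t|k|)}{|k|^2},
\qquad g_K=f_{2K}-f_K .
\]
The frequencies $|k|$ of $g_K$ lie in $[K,4K]$. Let $\omega\ge0$ be
smooth, supported in $(1/2,3)$ and of total mass one, and write
\[
\langle\phi\rangle=\frac1T\int\phi(t)\,\omega\Big(\frac tT\Big)\,dt .
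\]
Statements proved for all such $\omega$ pass to the interval $[T,2T]$,
by approximating its indicator from above and below. Implied constants
may depend on $\Lambda$, $\psi$, $\omega$ and the order of a moment,
but never on $B$. The rapid decay of $\hat\omega$ gives
\begin{equation}\label{eq:orth}
\langle g_Kg_{K'}\rangle=O(T^{-10})\qquad(K'\ge8K\ge8).
\end{equation}

\subsection{The variance near a rational form}\label{ss:var}

Let $B\in\BB$ with $d=d(B)\le1$, and write $h=h(B)$. Then $B/h$ lies in
a fixed compact set of positive definite matrices. For $(a,q)=1$ and
$m\in\Z^3$ put
\[
\gamma(a,q;m)=q^{-3}\sum_{x\bmod q}e\Big(\frac{aB[x]+m\cdot x}{q}\Big).
\]
Squaring out gives
$|\gamma|^2\le q^{-3}\#\{x\bmod q:\ 2Bx\equiv0\}$. The first elementary
divisor of $B$ is $1$, so
\begin{equation}\label{eq:gauss}
|\gamma(a,q;m)|^2\le8q^{-3}\min\big(\gcd(q,\det B)^2,\ h^3\big).
\end{equation}
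Hence $\Sing(B)$ is at most a constant times the number of divisors of
$\det B$. The term $q=1$ gives $\Sing(B)\ge1$. These bounds hold for
all $B\in\BB$.

Let $r_B(n)=\#\{x\in\Z^3:B[x]=n\}$. For fixed $B$ the next lemma is
classical (cf.\ \cite{J}). We need it uniformly in $B$.

\begin{lemma}\label{lem:rB}
For $h^{24}\le X_1\le X_2$,
\[
\sum_{X_1<n\le X_2}\frac{r_B(n)^2}{n^2}
=\frac{4\pi^2\Sing(B)}{h^3}\Big(\log\frac{X_2}{X_1}+O(1)\Big).
\]
\end{lemma}

\begin{proof}
Let $\Theta(\tau)=\sum_xe^{-2\pi B[x]/X}e(\tau B[x])$, and use the
Farey dissection of order $\sqrt X$. On the arc around $a/q$ write
$\tau=a/q+\beta$ and $z=1/X-i\beta$. Poisson summation gives
\[
\Theta(\tau)=(2hz)^{-3/2}\sum_{m\in\Z^3}\gamma(a,q;m)
\exp\Big(-\frac{\pi B^{-1}[m]}{2q^2z}\Big).
\]
On this arc $y:=\Re\big(1/(q^2z)\big)=1/(q^2X|z|^2)\gg1$. By
\eqref{eq:gauss} the terms $m\ne0$ contribute
\[
\ll (Xy)^{3/4}\sum_{m\ne0}e^{-cy|m|^2/h}\ll h^{3/2}X^{3/4}.
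\]
Integrate the squared modulus of the term $m=0$ over all arcs. We have
$\int_\R|z|^{-3}d\beta=2X^2$, and by \eqref{eq:gauss} completing the
integrals and the sum over $q$ costs $O(X^{3/2})$. The result is
$\Sing(B)X^2/(4h^3)+O(X^{3/2})$. Parseval and Cauchy--Schwarz now give
\begin{equation}\label{eq:abel}
\sum_{n\ge0}r_B(n)^2e^{-4\pi n/X}
=\frac{\Sing(B)X^2}{4h^3}+O(h^3X^{7/4}).
\end{equation}
Integrate this against $X^{-3}dX$ over $[X_1,X_2]$, and use
\[
\int_{X_1}^{X_2}e^{-4\pi n/X}\frac{dX}{X^3}
=\frac{1_{(X_1,X_2]}(n)}{(4\pi n)^2}
+O\Big(\sum_{i=1,2}X_i^{-2}e^{-n/X_i}\Big).
\]
By \eqref{eq:abel} and $X_1\ge h^{24}$, all the error terms contribute
$O(\Sing(B)/h^3)$.
\end{proof}

Put $K_*=\min(T,1/(Td))$, with $K_*=T$ if $d=0$. In this subsection and
the next we assume that
\[
2h^{12}\le K_1\le K_2,\qquad \varepsilon:=\frac{hK_2}{K_*}
\ \text{ is sufficiently small},
\]
and we study $G=f_{K_2}-f_{K_1}$.

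If $k\in\Lambda^*$ has coordinate vector $x$, write $n(k)=B[x]$. Then
$|k|=\sqrt{n(k)/h}\,(1+O(d))$, so
\begin{equation}\label{eq:cluster}
|k|=\sqrt{n(k)/h}+O(\varepsilon/T)\qquad(|k|\le2K_2).
\end{equation}
The distinct numbers $\pm\sqrt{n/h}$ that occur here are
$\gg1/(hK_2)\ge1/(\varepsilon T)$ apart. Thus the frequencies form
tight, well separated clusters. Write
\[
G(t)=-\frac1\pi\sum_ka_k\cos(2\pi t|k|),\qquad
b_n=\sum_{n(k)=n}a_k ,
\]
where $0\le a_k\le|k|^{-2}$.

\begin{proposition}\label{prop:var}
We have
\[
\langle G^2\rangle=(1+O(\varepsilon))\,\kappa(B)
\Big(\log\frac{K_2}{K_1}+O(1)\Big).
\]
\end{proposition}

\begin{proof}
Expand $G^2$ into exponentials. Two frequencies in the same cluster
receive the weight $\hat\omega(O(\varepsilon))=1+O(\varepsilon)$. Two
frequencies that are $j\ge1$ clusters apart receive the weight
$O(\varepsilon^2/j^2)$. Therefore
\[
\langle G^2\rangle=(1+O(\varepsilon))\frac1{2\pi^2}\sum_nb_n^2 .
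\]
We have $b_n\le(1+O(d))\,h\,r_B(n)/n$, with equality for
$5hK_1^2<n\le hK_2^2/2$. Also $b_n=0$ unless $hK_1^2/2<n\le5hK_2^2$.
Now apply lemma \ref{lem:rB}.
\end{proof}

\subsection{The higher moments}\label{ss:mom}

We follow the method of \cite{HB,HR,W}, which rests on the following
observation. For $z_1,\dots,z_p\ge0$, consider the polynomial
\begin{equation}\label{eq:norm}
\prod_{\pm}\big(X\pm\sqrt{z_1}\pm\dots\pm\sqrt{z_p}\big).
\end{equation}
Its coefficients are integer polynomials in the $z_i$. Its lowest
nonzero coefficient is, up to sign, the product of its nonzero roots.
In particular, if the $z_i$ are integers not exceeding $N$, then every
nonzero sum $\sum\pm\sqrt{z_i}$ has modulus $\gg N^{-2^{p-1}}$.

Let $\theta_m$, for $m$ squarefree, be independent and uniform on
$\R/\Z$. Consider any sum
\[
P(t)=-\frac1\pi\sum_{0<|k|\le2K_2}c_k\cos(2\pi t|k|),
\qquad 0\le c_k\le|k|^{-2}.
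\]
Define a random variable $P^*$ by replacing $t|k|$ with $j\theta_m$,
where $n(k)=j^2m$. In particular $G^*=\sum_mY_m$, with independent
centred summands
\[
Y_m=-\frac1\pi\sum_jb_{j^2m}\cos(2\pi j\theta_m).
\]

\begin{proposition}\label{prop:mom}
Let $p\ge1$ be an integer.
\begin{enumerate}
\item[(i)] If $K_2\le T^{2^{-p-3}}$, then
$\langle P^p\rangle=(1+O(\varepsilon))\,\E(P^*)^p+O(1/T)$.
\item[(ii)] If $p\ge3$ and $K_1\ge h^{100p}$, then
$\sum_m\E|Y_m|^p\ll K_1^{-1/50}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Expand $P^p$ into exponentials. All the coefficients have the same
sign, and $n(k)\ll K_2^3$. If $\sum\pm\sqrt{n(k_i)}\ne0$, then the
observation above and \eqref{eq:cluster} give
$\big|\sum\pm|k_i|\big|\gg T^{-1/4}$. These terms contribute $O(1/T)$ in
total. Every other term has weight $1+O(\varepsilon)$. Square roots of
squarefree integers are linearly independent over $\Q$, so these are
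exactly the terms that survive in $\E(P^*)^p$.

(ii) Fixing one coordinate and using the divisor bound for binary forms
gives $r_B(n)\ll_\epsilon n^{1/2}(hn)^\epsilon$. Since $b_n=0$ unless
$n\gg K_1^2$, it follows that
\[
b_n\ll K_1^{-1/(50p)}\,n^{-1/2+1/(50p)} .
\]
By the Hausdorff--Young inequality,
\[
\E|Y_m|^p\ll\Big(\sum_jb_{j^2m}^{\,p/(p-1)}\Big)^{p-1}
\ll K_1^{-1/50}\,m^{-p/2+1/50},
\]
which is summable over $m$.
\end{proof}

We have $\E(G^*)^4\le3(\E(G^*)^2)^2+\sum_m\E Y_m^4$. Hence
\begin{equation}\label{eq:fourth}
\langle G^4\rangle\ll1+\langle G^2\rangle^2
\qquad\text{if } K_1\ge h^{400}\text{ and } K_2\le T^{1/128}.
\end{equation}

\subsection{Thin shells}

\begin{proposition}\label{prop:smoothclt}
Let $\Lambda$ be generic, and suppose that $\rho\to0$, $M\rho\to\infty$
and $M=T^{o(1)}$. Then the law of
$(f_M(t+\rho)-f_M(t))/\sqrt{8\pi\rho}$ tends to the standard Gaussian.
\end{proposition}

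\begin{proof}
Let $w$ run over the primitive vectors of $\Lambda^*$, up to sign. The
numbers $|w|^2/A_{11}$ are pairwise non-proportional polynomials of
degree at most one in five algebraically independent numbers. They
therefore lie in distinct square classes of the field that these five
numbers generate. Hence the lengths $|w|$ are linearly independent over
$\Q$.

Grouping the multiples of each $w$, we get
\[
\begin{split}
f_M(t+\rho)-f_M(t)&=\frac2\pi\sum_{k\ne0}\psi\Big(\frac{|k|}M\Big)
\frac{\sin(\pi\rho|k|)}{|k|^2}\sin\big(\pi(2t+\rho)|k|\big)\\
&=\sum_wX_w(t|w|).
\end{split}
\]
Here each $X_w$ has period one and mean zero, and
\[
\sup|X_w|\ll\sum_{j\ge1}\frac{\min(1,\rho j|w|)}{j^2|w|^2}
\ll\rho\log\frac1\rho=o(\sqrt\rho).
\]
Apply \eqref{eq:norm} with $z_i=|k_i|^2/A_{11}$. By the strong
Diophantine property, a nonzero sum $\sum_{i\le p}\pm|k_i|$ with
$|k_i|\le2M$ has modulus at least $M^{-O_p(1)}$. So, up to an error
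$M^{O_p(1)}/T=o(\rho^{p/2})$, the $p$-th moment equals that of
$\sum_wX_w(\theta_w)$ with independent uniform $\theta_w$. This sum has
variance
\[
\frac4{\pi^2}\sum_{k\ne0}\psi\Big(\frac{|k|}M\Big)^2
\frac{\sin^2(\pi\rho|k|)}{|k|^4}
\sim\frac{16}\pi\int_0^\infty\frac{\sin^2(\pi\rho s)}{s^2}\,ds=8\pi\rho .
\]
Its summands are independent and uniformly $o(\sqrt\rho)$, so its
normalized moments tend to the Gaussian moments.
\end{proof}

\paragraph{Remark:} The same grouping shows that for generic $\Lambda$
the measure $\mu_\Lambda$ is the law of
$-2\pi\sum_w|w|^{-2}(\theta_w^2-\theta_w+\frac16)$, with $\theta_w$
independent and uniform on $[0,1]$. Its third moment is negative, so it
is not Gaussian.

\section{Bounding the contribution of close pairs}

\subsection{Statement of the results}

The quantity
\[
V(K)=\frac1T\int_{T/2}^{3T}g_K(t)^2\,dt
\]
is a weighted count of pairs of vectors of $\Lambda^*$, of length about
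$K$, whose lengths differ by about $1/T$ or less.

\begin{proposition}\label{prop:inverse}
For every lattice $\Lambda$ the following hold.
\begin{enumerate}
\item[(i)] $V(K)\ll1$ for $1\le K\le T$.
\item[(ii)] There is $C=C(\Lambda)\ge1$ with the following property. If
$R\ge2$, $R^C\le K\le RT$ and $V(K)\ge1/R$, then some $B\in\BB$
satisfies
\[
h(B)\le R^C,\qquad d(B)\le\frac{R^C}{KT}.
\]
\item[(iii)] The number of pairs $v,v'\in\Lambda$ with $|v|,|v'|\le4T$
and $\big||v|-|v'|\big|\le1/T$ is $O(T^4)$.
\end{enumerate}
\end{proposition}

\begin{corollary}
If $\Lambda$ is irrational, then $C_\Lambda<\infty$.
\end{corollary}

\begin{proof}
Fix a large $K$, take $R=K^{1/C}$, and let $T\to\infty$. Only finitely
many $B$ have $h(B)\le K$ and $d(B)\le1$, and none has $d(B)=0$. So
$\lim_TV(K)\le K^{-1/C}$. The sum of these limits over dyadic $K$
bounds the tail of the series $C_\Lambda$, up to a constant.
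\end{proof}

\subsection{Reduction to theta sums}

For $K\ge1$ define
\[
\begin{split}
\vartheta(\tau)&=\sum_{x\in\Z^3}e^{-A[x]/K^2}e(\tau A[x]),\\
\Gamma_\tau&=\big\{\big(u/K,\ K(2\tau Au-m)\big):\ u,m\in\Z^3\big\}.
\end{split}
\]
Let $\nu(\tau)$ be the number of points of the lattice $\Gamma_\tau$ of
length at most $1/2$.

\begin{lemma}\label{lem:theta}
We have $|\vartheta(\tau)|^2\ll K^3\nu(\tau)$. With
$I=[T/(32K),\,3T/K]$, we have
\[
V(K)\ll\frac1T\int_I\nu(\tau)\,d\tau+K^{-10}.
\]
\end{lemma}

\begin{proof}
Write $|\vartheta|^2$ as a sum over pairs $(y+u,y)$ and apply Poisson
summation in $y$. This gives
$|\vartheta(\tau)|^2\ll K^3\sum_{z\in\Gamma_\tau}e^{-c|z|^2}$. Any ball
of radius $1/4$ contains at most $\nu(\tau)$ points of $\Gamma_\tau$,
and the first claim follows.

For a fixed smooth $W$ supported in $[1,4]$, the function $K^2g_K(t)$
is the real part of
\[
\sum_xW\Big(\frac{\sqrt{A[x]}}K\Big)e^{-A[x]/K^2}e\big(t\sqrt{A[x]}\big)
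=\int_\R J(t,\tau)\,\vartheta(\tau)\,d\tau,
\]
where $J(t,\tau)=\int W(\sqrt s/K)\,e(t\sqrt s-\tau s)\,ds$. For
$t\in[T/2,3T]$ and $\tau\notin I$, integration by parts gives
$J\ll K^2(TK+|\tau|K^2)^{-100}$. These $\tau$ are negligible.

Put $\Phi(s)=\int_I\vartheta(\tau)e(-\tau s)\,d\tau$. The integral over
$I$ equals
\[
\int2\lambda\,W(\lambda/K)\,\Phi(\lambda^2)\,e(t\lambda)\,d\lambda .
\]
By two applications of Plancherel's theorem, the square of its
$L^2(dt)$ norm is $\ll K\int|\Phi|^2=K\int_I|\vartheta|^2$. Now divide
by $TK^4$ and use the first claim.
\end{proof}

\subsection{The gap principle}

The standard symplectic form takes the integer values
$u'\cdot m-u\cdot m'$ on $\Gamma_\tau$. Hence the points of length at
most $1/2$ span an isotropic subspace, of some dimension $j\le3$. Let
$\mu_1\le\dots\le\mu_j$ be the corresponding successive minima. A
nonzero point of length at most $1/2$ has $u\ne0$. Thus
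\begin{equation}\label{eq:minima}
\mu_i\ge\frac1K,\qquad
\nu(\tau)\ll\frac1{\mu_1\cdots\mu_j}\le K^3 .
\end{equation}
The next lemma is essentially due to G\"otze \cite{G}.

\begin{lemma}\label{lem:gap}
For every interval $I'$ of length one and every $Y\ge1$,
\[
\meas\{\tau\in I':\ \nu(\tau)\ge Y\}\ll Y^{-2/3},\qquad
\int_{I'}\min(\nu(\tau),Y)\,d\tau\ll Y^{1/3}.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first by integration. For the first
we may assume that $Y$ is large. If $\nu(\tau)\ge Y$, then
$\mu_1\le\mu$ for some $\mu\asymp Y^{-1/3}$. So there are $u,m\in\Z^3$
with
\[
0<|u|\le\mu K,\qquad |2\tau Au-m|\le\mu/K .
\]
Cover $\R^3$ by finitely many cones in each of which
$u^TAu'\asymp|u||u'|$. Sort the values of $\tau$ into classes,
according to the cone of $u$ and the dyadic range $U\le|u|<2U$. For
$\tau,\tau'$ in one class,
\[
2(\tau-\tau')\,u^TAu'=m\cdot u'-m'\cdot u+O(\mu U/K),
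\]
and $\mu U/K\le\mu^2$ is small. If $|\tau-\tau'|\le c/U^2$ with $c$
small, then the integer on the right vanishes, and so
$|\tau-\tau'|\ll\mu/(UK)$. The class therefore has measure
$\ll U^2\cdot\mu/(UK)$ in $I'$. Summing over dyadic $U\le\mu K$ gives
$O(\mu^2)$.
\end{proof}

Taking $Y\asymp K^3$ gives $\int_{I'}\nu\ll K$. With lemma
\ref{lem:theta} this proves part (i) of proposition \ref{prop:inverse}.
It also gives $\int_{-1}^1|\vartheta|^2\ll K^4$. Apply the last bound
to the Gram matrix of $\Lambda$, with $K=T$. The pairs in part (iii)
satisfy $\big||v|^2-|v'|^2\big|\le8$, and majorizing this condition by
a Fej\'er kernel proves (iii).

\subsection{Finding the rational approximation}

We now prove part (ii). We take $C$ large, so that $K$ exceeds every
power of $R$ and every constant that appears below.

\paragraph{Step 1:} By lemma \ref{lem:theta}, $\int_I\nu\gg T/R$. Since
$K\le RT$, the interval $I$ is covered by $O(RT/K)$ unit intervals.
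Take $Y=cK^3/R^6$ with $c$ small. By lemma \ref{lem:gap}, the points
with $\nu\le Y$ account for at most half of the integral. As
$\nu\ll K^3$, the set $E=\{\tau\in I:\nu(\tau)>Y\}$ satisfies
\[
\meas E\gg\frac{T}{RK^3}.
\]

\paragraph{Step 2:} Let $\tau\in E$. By \eqref{eq:minima} we have $j=3$
and $\mu_3\ll R^6/K$. So there are three linearly independent pairs
$(u_i,m_i)$ with
\[
|u_i|\ll R^6,\qquad|2\tau Au_i-m_i|\ll R^6K^{-2}.
\]
The $u_i$ themselves are independent. Otherwise they would satisfy an
integer relation with coefficients $O(R^{12})$. The same combination of
the $m_i$ would be an integer vector of size $O(R^{18}K^{-2})$, hence
zero, a contradiction.

By Cramer's rule there is an integer $1\le q\ll R^{18}$ such that
$2q\tau A$ is within $O(R^{18}K^{-2})$ of an integer matrix.

\paragraph{Step 3:} Let $n$ be the integer nearest to $2q\tau A_{11}$,
and put $\alpha=A/A_{11}$. Since $\tau\gg1/R$, we have $1\le n\le X$,
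where $X\asymp R^{19}T/K$. All entries of $n\alpha$ are within $\eta$
of integers, where $\eta\asymp R^{18}K^{-2}$.

A given $n$ arises from a set of $\tau$ of measure
$\ll\sum_q\eta/q\ll R^{19}K^{-2}$. By step 1, at least $\sigma X$
different integers $n$ arise, with $\sigma\gg R^{-39}$.

\paragraph{Step 4:} This step is Vinogradov's lemma. Among these
integers and $0$, two differ by some $n_0$ with $1\le n_0\le1/\sigma$.
Suppose that an entry of $n_0\alpha$ has distance $\beta>0$ from $\Z$.
Then $\beta\le2\eta$. Along a residue class modulo $n_0$, the
corresponding entry of $n\alpha$ moves modulo one in steps of length
$\beta$. Counting its visits to $[-\eta,\eta]$ gives
\[
\sigma X\le n_0\cdot\frac{4\eta}\beta\Big(2+\frac{X\beta}{n_0}\Big)
=\frac{8n_0\eta}\beta+4\eta X .
\]
Since $4\eta\le\sigma/2$, we obtain
\[
\beta\le\frac{16\eta}{\sigma^2X}\ll\frac{R^{77}}{KT}.
\]
Thus $n_0\alpha$ is within $O(R^{77}/(KT))$ of an integer matrix, which
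is necessarily symmetric and positive definite. Dividing it by the
greatest common divisor of its entries gives $B\in\BB$ with
$h(B)\ll R^{39}$ and $d(B)\ll R^{77}/(KT)$. As $R\ge2$, the constants
are absorbed by increasing $C$. \qed

\section{Unsmoothing}

\subsection{Approximating the sharp remainder}

\begin{lemma}\label{lem:sharp}
For every lattice and $T\le K\le T^2$, we have
$\langle(F-f_K)^2\rangle\ll T/K$.
\end{lemma}

\begin{proof}
Let $f$ be the tempered distribution on $\R$ defined by the series
\eqref{eq:series}. Apply Poisson summation to $g(|x|)/|x|$, where $g$
is an odd Schwartz function. This gives Guinand's formula
\[
f'=\sum_{v\in\Lambda\setminus\{0\}}
\frac{\delta_{|v|}-\delta_{-|v|}}{|v|}-4\pi t-2\delta_0' .
\]
So $f$ is a function on $t>0$, and $d\Delta_\Lambda=t\,df$ there. Hence
\begin{equation}\label{eq:parts}
\Delta_\Lambda(t)=tf(t)-\int_1^tf(s)\,ds+O(1).
\end{equation}

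Let $\phi$ be the Schwartz function with $\hat\phi=\psi$, and put
$\chi(s)=1_{s\ge0}-\int_{-\infty}^s\phi$. The function $\chi$ is odd
away from $0$, bounded and rapidly decreasing. We have
$f-f_K=f'*\chi(K\,\cdot)$, so for $t,K\ge1$,
\begin{equation}\label{eq:high}
f(t)-f_K(t)=\sum_{v\ne0}\frac{\chi\big(K(t-|v|)\big)}{|v|}+O(K^{-2}).
\end{equation}

To bound the integral in \eqref{eq:parts}, choose $K=t$. Termwise
integration gives $\int_1^tf_K\ll\log t$. Since $\chi$ has a rapidly
decreasing primitive, \eqref{eq:high} gives $\int_1^t(f-f_K)\ll1$.
Therefore $F(t)=f(t)+O(t^{-1}\log t)$.

Now let $T\le K\le T^2$. Let $n_j$ be the number of $v\in\Lambda$ with
$|v|\le4T$ and $j\le K|v|<j+1$. For $t\in[T/2,3T]$, \eqref{eq:high}
gives
\[
|f(t)-f_K(t)|\ll\frac1T\sum_j\frac{n_j}{(1+|Kt-j|)^2}+K^{-2}.
\]
The mean square of the first term is $\ll T^{-3}K^{-1}\sum_jn_j^2$.
This is $O(T/K)$ by proposition \ref{prop:inverse}(iii).
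\end{proof}

\subsection{The resonant range}

In this subsection $\Lambda$ is irrational and $T$ is large. There is
at most one $B\in\BB$ with
\[
h(B)\le(\log T)^{2C},\qquad d(B)\le T^{-1/2}.
\]
Indeed, for two such matrices $B'_{11}B-B_{11}B'$ is an integer matrix
of size $o(1)$. We denote this matrix by $B_T$ when it exists, and use
$h$, $d$, $K_*$ for its parameters, as in section \ref{ss:var}. Since
$\Lambda$ is irrational, $h\to\infty$ as $T\to\infty$.

Put $H=\exp(\log^2h)$. Let $K_1$ be the smallest power of two with
$K_1\ge H$, and $K_2$ the largest with $K_2\le K_*/H$. Define
\[
G_T=f_{K_2}-f_{K_1}
\]
if $B_T$ exists and $K_2>K_1$. Otherwise put $G_T=0$.

Every $B\ne B_T$ contributes $o(1)$ to $\RR(T)$, because either
$d(B)>1/T$ or $\kappa(B)=o(1/\log T)$. Also $\kappa(B_T)\log H\to0$ and
$\varepsilon\le h/H\to0$. Proposition \ref{prop:var} therefore gives
\begin{equation}\label{eq:GT}
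\langle G_T^2\rangle=(1+o(1))\,\RR(T)+o(1).
\end{equation}

\begin{proposition}\label{prop:unsmooth}
For every irrational lattice, with $M$ running over powers of two,
\[
\lim_{M\to\infty}\ \limsup_{T\to\infty}\
\big\langle(F-f_M-G_T)^2\big\rangle=0 .
\]
\end{proposition}

\begin{proof}
Put $L=M^{1/C}$, which we may assume is at least $2$. Let $K_3$ be the
power of two in $(LT/2,LT]$. By lemma \ref{lem:sharp},
$\langle(F-f_{K_3})^2\rangle\ll1/L$. For large $T$,
\[
f_{K_3}-f_M-G_T=\sum_{K\in\mathcal K}g_K ,
\]
where $\mathcal K$ consists of the powers of two in $[M,K_3)$ that do
not occur in $G_T$. By \eqref{eq:orth} it suffices to bound
$\sum_{K\in\mathcal K}V(K)$.

For $K\in\mathcal K$ take
\[
R=\min\Big(K^{1/C},\ \log^2T,\ \tfrac12\max(h,KTd)^{1/C}\Big),
\]
omitting the last entry if $B_T$ does not exist. For large $T$ we have
$R\ge L$, so $R^C\le K\le RT$. Suppose that $V(K)\ge1/R$. Proposition
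\ref{prop:inverse}(ii) then provides a matrix $B$ with
$h(B)\le(\log T)^{2C}$ and $d(B)\le1/T$. It must be $B_T$, and so
$\max(h,KTd)\le R^C$. This contradicts the choice of $R$. Hence
\[
V(K)\le K^{-1/C}+(\log T)^{-2}+2\max(h,KTd)^{-1/C}.
\]
The first two terms sum to $O(1/L)+o(1)$.

For the third, note that each $K\in\mathcal K$ satisfies $K<2H$ or
$K>K_*/(2H)$. Only $O(\log(LH))$ such $K$ are at most $LhK_*$, and each
contributes $O(h^{-1/C})$. If $K>LhK_*$, then $K_*<T$, so
$KTd=K/K_*>h$. These $K$ give a geometric series with sum
$O(h^{-1/C})$. The total is $O(h^{-1/C}\log(LH))=o(1)$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of theorem \ref{thm:var}]
For fixed $M$ we have $\langle f_MG_T\rangle\to0$, since the
frequencies of $G_T$ tend to infinity. Also $\langle f_M^2\rangle$ has
a limit, and this limit tends to $C_\Lambda>0$ as $M\to\infty$. The
theorem follows from \eqref{eq:GT} and proposition
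\ref{prop:unsmooth}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Suppose that $\Lambda$ is irrational and satisfies \eqref{eq:D}. Since
$h(B_T)\to\infty$, we get $\RR(T)\to0$, and so
$\langle G_T^2\rangle\to0$. By proposition \ref{prop:unsmooth}, $F$ is
the $B^2$-limit of the trigonometric polynomials $f_M$. Each $f_M$ has
a limiting distribution, by the Kronecker--Weyl theorem, and these
distributions converge to $\mu_\Lambda$. So $F$ has the limiting
distribution $\mu_\Lambda$.

Next suppose that $\Lambda$ is irrational and \eqref{eq:D} fails. Then
there are $u_0>0$ and a sequence of matrices $B$ with $h\to\infty$ and
$\kappa\log(1/d)\ge200u_0$, where $\kappa=\kappa(B)$. For a fixed
$u\in[0,u_0]$ take
\begin{equation}\label{eq:T}
T=d^{-1}e^{-u/\kappa}.
\end{equation}
Then $d\le1/T$ and $\log T\gg1/\kappa\gg h^{3/4}$, so $B=B_T$. Moreover
\[
K_*=e^{u/\kappa}\le T^{1/199},\qquad\RR(T)\to u .
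\]
By \eqref{eq:GT} and \eqref{eq:fourth}, $\langle G_T^4\rangle$ stays
bounded. Proposition \ref{prop:unsmooth} then shows that $F^2$ is
uniformly integrable along this sequence. By theorem \ref{thm:var}, a
limiting distribution of $F$ would have second moment $C_\Lambda+u$.
This cannot hold for both $u=0$ and $u=u_0$.

Finally let $\Lambda$ be rational, so that $d(B)=0$ for some $B$. Take
$G=f_{K_2}-f_{K_1}$, where $K_1$ is a large fixed power of two and
$K_2$ is the largest power of two not exceeding $T^{1/128}$.
Proposition \ref{prop:var} and \eqref{eq:fourth} give
\[
\langle G^2\rangle\asymp\log T,\qquad\langle G^4\rangle\ll\log^2T .
\]
Proposition \ref{prop:inverse}(i), lemma \ref{lem:sharp} and
\eqref{eq:orth} give
\[
\langle F^2\rangle\ll\log T,\qquad\langle(F-G)G\rangle\ll\sqrt{\log T}.
\]
By H\"older's inequality, for every fixed $Y$ and all large $T$,
\[
\log T\ll\langle FG\rangle\ll
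Y\sqrt{\log T}+\langle1_{|F|>Y}\rangle^{1/4}\log T .
\]
So $\liminf_T\langle1_{|F|>Y}\rangle$ is bounded below independently of
$Y$. The laws of $F$ are not tight, and there is no limiting
distribution.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:conv}]
Take a sequence of matrices $B$ with $\kappa\log(1/d)\to\infty$, and
define $T$ by \eqref{eq:T}. As before, $B=B_T$ and $\RR(T)\to u$. If
$u=0$ then $G_T=0$, and proposition \ref{prop:unsmooth} gives the
result.

Let $u>0$. Now $K_*=T^{o(1)}$, and $K_1$ exceeds every fixed power of
$h$. So proposition \ref{prop:mom} applies for every $p$. For fixed
$M$, the moments of $f_M+G_T$ are asymptotically those of
$f_M^*+\sum_mY_m$.

The variable $f_M^*$ is bounded, and its moments tend to those of the
limiting distribution of $f_M$. It involves only $O_M(1)$ of the
$\theta_m$. By proposition \ref{prop:mom}(ii), the corresponding $Y_m$
tend to zero in every $L^p$. The sum of the other $Y_m$ is independent
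of $f_M^*$. Its variance tends to $u$, and its higher cumulants tend to
zero by the same estimate. Hence the law of $f_M+G_T$ tends to the
convolution of the limiting distribution of $f_M$ with the Gaussian of
variance $u$. Let $M\to\infty$ and use proposition
\ref{prop:unsmooth}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:shell}]
For a generic lattice we have $d(B)\gg h(B)^{-C'}$ for some $C'$. Apply
proposition \ref{prop:inverse}(ii) with $R=K^c$, where $c>0$ is small
and $K\le T^{1+c}$. For large $K$ its conclusion is impossible, so
$V(K)\ll K^{-c}$ in this range. Lemma \ref{lem:sharp} and
\eqref{eq:orth} now give
\[
\langle(F-f_M)^2\rangle\ll M^{-c}
\]
for every power of two $M\le T$. Choose $M\asymp\rho^{-2/c}$. Then
$M=T^{o(1)}$ and $M\rho\to\infty$. Since
\[
S_\Lambda(t,\rho)=F(t+\rho)-F(t)+\frac\rho tF(t+\rho),
\]
the difference between $S_\Lambda(t,\rho)$ and $f_M(t+\rho)-f_M(t)$ has
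mean square $O(\rho^2)=o(\rho)$ on $[T,2T]$. Proposition
\ref{prop:smoothclt} completes the proof.
\end{proof}

\end{document}
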